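# The shortest closed geodesic with k self-intersections is a corkscrew, for every k

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a closed geodesic with $k\ge1$ self-intersections on a complete orientable hyperbolic surface has length at least $2\operatorname{arccosh}(2k+1)$. Equality holds only for corkscrew geodesics on the thrice-punctured sphere. This settles a problem of Basmajian, whose answer was known for $k\le2$ and for $k>1750$. The proof is an induction, based on cut-and-paste at a crossing where two lifts have the longest overlap in a tree.

## 1. Introduction

Surfaces are complete, orientable and hyperbolic. Intersections are transverse and are counted with multiplicity. Let $M_k$ be the infimum, over all surfaces, of the lengths of closed geodesics with at least $k$ self-intersections.

Write the thrice-punctured sphere as $Y=\mathbb H^2/\langle E,F\rangle$, where
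$$E=\begin{pmatrix}1&2\\0&1\end{pmatrix},\qquad F=\begin{pmatrix}1&0\\2&1\end{pmatrix}.$$
For $k\ge1$, a *$k$-corkscrew* is the closed geodesic of $E^kF$, or its image under an isometry of $Y$. Its trace is $4k+2$, so its length is $2\operatorname{arccosh}(2k+1)$. The axis of $E^kF$ is a semicircle of diameter $2\sqrt{k^2+k}>2k$. It crosses its translates by $E,\dots,E^k$ at different angles, so the corkscrew has at least $k$ self-intersections.

Basmajian [B] introduced the problem of determining $M_k$. The conjectured answer is $M_k=2\operatorname{arccosh}(2k+1)$ for all $k\geq1$; see [S1, Conjecture 1.1]. The previous results are as follows.

- Yamada [Y] proved the case $k=1$.
- Basmajian [B] proved $\frac12\log\frac k2\le M_k\le2\operatorname{arccosh}(2k+1)$.
- Shen and Wang [SW] proved $M_k\sim2\log k$.
- Basmajian, Parlier and Vo [BPV] proved the conjecture, and identified the minimizers, for $k\ge10^{13350}$.
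- Shen proved it for $k>1750$ [S1] and for $k=2$ [S2].

We prove the conjecture for every $k$, including the open range $3\le k\le1750$, and find all minimizers. We use none of the results above.

### Statements

Let $X=\mathbb H^2/\Gamma$. For $g\in\Gamma\smallsetminus\{1\}$ put
$$T(g)=|\operatorname{tr}g|=2\cosh(\ell(g)/2),$$
where $\ell(g)=0$ for parabolic $g$. Let $i(g,h)$ be the number of double cosets $\langle g\rangle f\langle h\rangle$ for which the axes of $g$ and $fhf^{-1}$ cross. It is $0$ if $g$ or $h$ is parabolic. The self-intersection number is $s(g)=i(g,g)/2$. An element is *primitive* if it is not a proper power.

**Theorem 1.** *Every $g\ne1$ satisfies*
$$T(g)\ge4s(g)+2 .$$
*For hyperbolic $g$, equality holds exactly when $X=Y$ and $g$ is a corkscrew. Hence $M_k=2\operatorname{arccosh}(2k+1)$ for every $k\ge1$, and only the $k$-corkscrews attain it.*

In particular, for every $k$, the shortest geodesics on $Y$ with at least $k$ self-intersections have exactly $k$.

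The induction also proves an inequality for systems of curves. For a list $D=(g_1,\dots,g_r)$, with repetitions allowed, put
$$k(D)=\sum_p s(g_p)+\sum_{p<q}i(g_p,g_q).$$

**Theorem 2.** *If $g_1,\dots,g_r$ are primitive, then*
$$T(g_1)\cdots T(g_r)\ge 2^r+4k(D).$$
*For $r=2$, equality implies that both elements are parabolic, or that they are simple closed geodesics meeting once.*

The two systoles of the square once-punctured torus give equality.

### The method

Neumann-Coto and Scott [NS] control how closely two lifts of a geodesic follow each other by the overlap of their axes in a tree dual to cutting geodesics. They start from two facts. A segment of an axis cannot overlap a reversed translate of itself, and distinct lifts cannot overlap for a full period.

We use this overlap to choose a crossing at which to cut and paste. At a suitable crossing of longest overlap, the two facts show that either only one crossing is lost, or the extra losses are paid for by self-intersections of the other smoothing. Trace identities then convert this count into a length estimate.

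The use of trace identities with controlled signs is in the spirit of D. Thurston [T]. Smoothings that lose exactly one crossing are studied by Arenas and Neumann-Coto [AN]. We need no result from these two papers. The bookkeeping in Section 5 borrows from Rauzy graphs and from covering relations in the Bruhat order.

## 2. Preliminaries

Both theorems are trivial if $\Gamma$ is elementary. Otherwise, pass to a finitely generated nonelementary subgroup containing the given elements and representatives of the relevant double cosets. This changes neither traces nor intersection numbers. Every surface has area at least $2\pi$, so $Y$ covers no other surface. We may therefore assume that $\Gamma$ is finitely generated. Its length spectrum is then discrete.

**Recognizing corkscrews.** We will use the following observation.

> **(K)** If $a$, $c$ and $a^{-1}c$ are parabolic and $ac$ is hyperbolic, then $X=Y$ and $a^Nc$ is an $N$-corkscrew for each $N\geq 1$.

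Indeed, $a$ and $c$ have distinct fixed points. Conjugate in $PGL_2(\mathbb R)$ so that $a=E$ and $c=\left(\begin{smallmatrix}1&0\\t&1\end{smallmatrix}\right)$ with $t\neq0$. Then $|2-2t|=2$ forces $t=2$.

**Traces.** In $SL_2(\mathbb R)$ we have
$$\operatorname{tr}ab+\operatorname{tr}a^{-1}b=\operatorname{tr}a\operatorname{tr}b,$$
$$\operatorname{tr}[a,b]=\operatorname{tr}^2a+\operatorname{tr}^2b+\operatorname{tr}^2ab-\operatorname{tr}a\operatorname{tr}b\operatorname{tr}ab-2 .$$
Moreover, $\operatorname{tr}[a,b]<2$ exactly when $a$ and $b$ are hyperbolic with crossing axes; see [G]. In that case the law of cosines gives
$$T(a)T(b)=T(ab)+T(a^{-1}b),\qquad \ell(a^{\pm1}b)<\ell(a)+\ell(b).\tag{1}$$

**Cut-and-paste inequalities.** Take a locally finite $\Gamma$-invariant family of geodesics in $\mathbb H^2$. Let $d(p,q)$ count the members separating $p$ from $q$, plus half of those containing exactly one of the two points. This invariant pseudometric is additive along geodesics. Hence, for hyperbolic $g$, the displacement $d(p,gp)$ is least on the axis of $g$. Taking the family of lifts of $\mu$ gives
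$$i(\mu,ab)\le i(\mu,a)+i(\mu,b)\quad\text{if the axes of $a$ and $b$ cross.}\tag{2}$$

Call $\gamma=ab$ a *loop decomposition* if the axis of $\gamma$ crosses its image under $a^{-1}$ at a point $o$, and $ao$ lies strictly between $o$ and $\gamma o$. Then $a$ and $b$ are the two loops at a self-intersection of $\gamma$. The conjugate $ba$ has the loop decomposition $b\cdot a$. Additivity gives
$$d(o,ao)+d(o,bo)=d(o,\gamma o),\qquad\text{so}\qquad i(\mu,a)+i(\mu,b)\le i(\mu,\gamma).\tag{3}$$
Both loops have a corner, so $\ell(a)+\ell(b)<\ell(\gamma)$.

If $s(c)=0$, then
$$i(c,gh)\le\max\{i(c,g)+i(c,h),\ i(c,g^{-1}h)\}.\tag{4}$$
For parabolic $c$ this is trivial. Otherwise $i(c,\cdot)$ is a multiple of the translation length $|\cdot|$ on the tree dual to the lifts of $c$. If the axes or fixed sets of $g$ and $h$ in that tree meet, then $|gh|\le|g|+|h|$. If they are disjoint, then $|gh|=|g^{-1}h|$; see [CM, §1].

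**Collars.** The collar lemma [Bu] gives a simple closed geodesic $c$ an embedded collar of half-width $\rho$, where $\sinh\rho\,\sinh(\ell(c)/2)=1$.

**Lemma 3.** *Let $c$ be hyperbolic with $s(c)=0$. Put $\Delta=T(c)^2-4$, $J=i(c,g)$ and $y=T(g)$.*

*(a) $\Delta(y^2-4)\ge16J^2$, and the inequality is strict if $J\ge2$.*

*(b) If $c$ is primitive and $J\ge2$, then $\Delta(y-2)\ge4J^2$.*

*(c) If $c$ is primitive and $J\ge1$, then $y-2+2\Delta>4J$.*

*Proof.* For primitive $c$ we have $y\ge2\cosh J\rho$ and $\sinh^2\rho=4/\Delta$. The inequality $\sinh rt>r\sinh t$, for $r>1$ and $t>0$, gives (a), first for primitive $c$ and then for its powers. It also gives (b), since
$$y-2\ge4\sinh^2(J\rho/2)\ge J^2\sinh^2\rho .$$
For $J\ge2$, part (c) follows from $4J^2/\Delta+2\Delta\ge4\sqrt2J$. For $J=1$, part (a) and the AM–GM inequality give $y+2\Delta>4/\sqrt\Delta+2\Delta\ge6$. ∎

## 3. Traces at a self-intersection

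**Lemma 4.** *Let $\gamma=ab$ be hyperbolic, and suppose that its axis crosses its image under $a^{-1}$. Put $x=T(a)$, $y=T(b)$, $z=T(a^{-1}b)$ and $T=T(\gamma)$.*

*(a) Either $T=xy+z$ or $T=xy-z$. We call the decomposition positive or negative accordingly.*

*(b) It is a loop decomposition if and only if $\max(x,y)<T$.*

*(c) Suppose it is negative and $x\le y$. Then $b$ is hyperbolic and its axis crosses its image under $a^{-1}$. If moreover $\gamma=ab$ is a loop decomposition, so is $b=a\cdot(a^{-1}b)$.*

The hypothesis also holds for $ba$, so $a$ and $b$ may be interchanged.

*Proof.* Take $\gamma=\operatorname{diag}(e^{L/2},e^{-L/2})$ and $a=\left(\begin{smallmatrix}p&q\\r&p'\end{smallmatrix}\right)$. The axes cross exactly when $pp'qr<0$, that is, when $-1<qr<0$. Put
$$\tau=\operatorname{tr}[a,b]=\operatorname{tr}[a,\gamma]=2-qr(T^2-4).$$
Crossing is thus equivalent to
$$2<\tau<T^2-2.\tag{5}$$
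Choose the sign of $a$ so that $p=\kappa e^{t/2}$ and $p'=\kappa e^{-t/2}$, with $0<\kappa<1$. Then $a$ and $b=a^{-1}\gamma$ have the positive traces
$$x=2\kappa\cosh\frac t2,\qquad y=2\kappa\cosh\frac{L-t}2 .$$
The trace identity gives (a).

The crossing point $o$ satisfies $|o|^2=-qp'/(pr)$ and $|ao|=e^t|o|$. So we have a loop decomposition exactly when $0<t<L$. In that range $x,y<T$. If $t\ge L$, then $x\ge y\cosh(L/2)\ge T$. Similarly, $t\le0$ gives $y\ge T$. This proves (b).

In the negative case, $z$ and $T$ are the roots of
$$Q(\xi)=\xi^2-xy\,\xi+x^2+y^2-2-\tau .$$
Since $T>2$ and $z\ge2$,
$$x^2+y^2-2-\tau=Tz>T+z=xy\ge x^2 .$$
Thus $2<\tau<y^2-2$. Criterion (5), applied to $b$, gives the first claim of (c).

Next, $0\le Q(2)=(y-x)^2+2-\tau$, so $x<y$. Also
$$Q(y)<(x-2)(x+2-y^2)\le0,$$
so $y$ lies strictly between $z$ and $T$. For a loop decomposition $y<T$, and hence $z<y$. Now apply (b) to $b=a\cdot(a^{-1}b)$. ∎

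**Lemma 5.** *Let $\gamma=ab$ be a negative loop decomposition with $x=T(a)\le y=T(b)$. Assume Theorem 1 for $a$ and $b$. Then*
$$T(\gamma)-y\ge2x.\tag{6}$$
*If $a$ is primitive, then also*
$$T(\gamma)-y\ge4\big(s(a)+i(a,b)+1\big),\tag{7}$$
*and equality in (7) implies that $\gamma$ is a corkscrew.*

*Proof.* First suppose $s(a)\ge1$, so that $x\ge6$. By Lemma 4(c), $a$ is a loop of $b$, and $T(a^{-1}b)<y$. Hence
$$T(\gamma)-y>(x-2)y\ge4y .$$
By (3), $i(a,b)\le i(b,b)=2s(b)$. So the right side of (7) is at most $(x-2)+2(y-2)+4<4y$. Both inequalities follow, and both are strict.

Now suppose $s(a)=0$. By Lemma 4(c), in any negative decomposition with $a$ as a factor, $a$ has the smaller trace. We can therefore keep splitting off $a$ until a positive decomposition appears. The process stops because the traces decrease in a discrete set.

We obtain $\gamma=a^Nc$ with $N\ge2$, where the numbers $t_j=T(a^jc)$ satisfy
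$$t_1=xt_0+t_{-1},\qquad t_j=xt_{j-1}-t_{j-2}\quad(2\le j\le N).$$
The differences $t_j-t_{j-1}$ are nondecreasing for $1\le j\le N$. With $\Delta=x^2-4$, this gives
$$\begin{aligned}T(\gamma)-y\ \ge\ t_2-t_1&=(x^2-x-1)t_0+(x-1)t_{-1}\\&\ge4+2\Delta+(t_0-2)+(t_{-1}-2).\end{aligned}\tag{8}$$
Since $4+2\Delta\ge2x$, (6) follows.

Put $J=\max\{i(a,c),i(a,a^{-1}c)\}$. By (4) and induction, $i(a,a^jc)\le J$ for all $j\geq0$. In particular $i(a,b)\le J$. If $J\ge1$, then (8) and Lemma 3(c) give $T(\gamma)-y>4+4J$. If $J=0$, then (8) gives (7) directly. Equality then forces $x=t_0=t_{-1}=2$, and (K) applies. ∎

## 4. The tree

Choose finitely many disjoint simple complete geodesics on $X$, and call their lifts *walls*. The group $\Gamma$ acts on the dual tree $\mathcal T$. It does not invert any edge, because it is torsion-free and preserves orientation. The *lines* of a curve are the axes in $\mathcal T$ of its conjugates. Two lines *cross* if the corresponding axes in $\mathbb H^2$ cross. Disjoint lines do not cross.

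**Lemma 6.** *Given a finite set $D$ of closed geodesics, the walls can be chosen so that the following hold.*

*(W1) Each member of $D$ crosses a wall, and so has lines.*

*(W2) Two crossing lines of $D$ share an edge. Their intersection is fixed pointwise only by the identity, as is any segment with at least two edges.*

*(W3) No element fixes a vertex of a line of $D$ and carries one of the two edges of the line at that vertex to the other.*

*Proof.* If $X$ is not closed, use an ideal triangulation whose arcs run out of the cusps and funnels. For $X=Y$, use the three arcs joining distinct cusps. The action is free and $\mathcal T$ is trivalent. Crossing geodesics pass through a common triangle, so they cross a common side. All three properties follow.

Now let $X$ be closed, and fix a pants decomposition $P$. Two distinct lifts of curves of $P$ have trivial common stabilizer. We use the following standard facts [PH, Bo].

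- Weighted simple closed curves are dense in the space of measured laminations. So are the minimal laminations whose complementary regions are ideal triangles.
- The laminations whose intersection numbers with the three cuffs of each pair of pants satisfy the strict triangle inequalities form a nonempty open set. Every arc of such a lamination in a pair of pants joins two different cuffs.
- If $\phi_c$ is the Dehn twist about $c$, then $\phi_c^N(D)/N\to i(c,D)\,c$ as geodesic currents.

Choose a minimal lamination $\Lambda$ with triangular complementary regions in that open set. Since $i(\Lambda,D)>0$, a diagonal argument gives mapping classes $\phi_j$ and numbers $t_j\to\infty$ with $\phi_j(D)/t_j\to\Lambda$.

We claim that every limit in $\mathbb H^2$ of lifts $l_j$ of the geodesics $\phi_j(D)$ is a leaf of $\widetilde\Lambda$. If not, the limit crosses a leaf, because the complementary regions are triangles. Then a subarc of $l_j$ shorter than the systole is crossed by unboundedly many lifts of $\phi_j(D)$. But that number is at most $i(D,D)$. This proves the claim.

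Every half-leaf of $\Lambda$ crosses $P$ transversely infinitely often. Suppose that $l_j$ passes through a point $p_j$. Translate the $p_j$ into a compact set and pass to a subsequence, so that $l_j$ converges to a leaf. For large $j$, the paths of $l_j$ and of the leaf in the tree dual to $P$ agree for any prescribed number of edges on either side of $p_j$. If two lifts cross at $p_j$, their limits are leaves with a common point, so the limits coincide.

It follows, by contradiction, that for large $j$:

- every member of $\phi_j(D)$ crosses $P$;
- every arc of $\phi_j(D)$ in a pair of pants joins different cuffs;
- any two crossing lifts cross at least two common lifts of $P$.

These properties are topological. So the walls defined by $\phi_j^{-1}(P)$ satisfy (W1)–(W3). ∎

The next lemma is the form of [NS, Lemma 1.1] that we need.

**Lemma 7.** *Let a line satisfying (W3) contain a directed segment $\sigma$ with at least one edge, and a translate $h\sigma$ pointing the opposite way. Then $\sigma\cap h\sigma=\emptyset$.*

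*Proof.* On $\sigma$, the element $h$ acts as a reflection of the line. If the segments meet, the centre of the reflection lies in $\sigma$ and is fixed by $h$. Then $h$ either inverts an edge or violates (W3). ∎

In particular, the intersection of two crossing lines of $D$ has trivial setwise stabilizer.

The tree is planar. Draw a directed segment $\sigma$ from left to right. The edges that can precede it, its *in-edges*, are ordered from bottom to top, and so are its *out-edges*. Reversing $\sigma$ exchanges in with out, and top with bottom.

**Crossing criterion.** Two lines whose intersection is $\sigma$ cross exactly when their in-edges and their out-edges are in opposite orders.

For hyperbolic elements this says that the endpoints are linked. The line of a parabolic element always turns to the same side, so the criterion correctly says that it crosses nothing.

## 5. Surgery at a longest overlap

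**Proposition 8.** *Let $D$ consist of one primitive closed geodesic, or of two distinct ones, and suppose $k=k(D)\ge1$. For suitable representatives in $\Gamma$, one of the following holds.*

**(M)** *$D=(a,b)$, the axes of $a$ and $b$ cross, $s(ab)\ge k-1$, and $ab$ is not a corkscrew.*

**(S)** *A member $\gamma$ has a loop decomposition $\gamma=ab$ with $a$ and $b$ primitive. Replacing $\gamma$ by $a,b$ gives a list $D'$ with $k(D')\ge k-1$.*

**(R)** *A member is a product $\gamma=uv$ of nontrivial elements, where $\delta=uv^{-1}$ is primitive, is not a corkscrew, and satisfies*
$$T(\gamma)=T(\delta)+T(u)T(v).$$
*Replacing $\gamma$ by $\delta$ gives a list $D'$ such that, for some integer $\lambda\geq0$,*
$$k(D')\ge k-1-2\lambda,\qquad k(D')\ge\lambda,\qquad s(u)+s(v)+s(g)\ge\lambda .$$
*Here $g$ is the other member of $D$. Its term is omitted if there is none.*

*Proof.* Use the walls of Lemma 6. Distinct lines share no ray, and there are finitely many orbits of crossing pairs. Let $n\ge1$ be the largest number of edges shared by two crossing lines of $D$. Let $w$ be such a shared segment, with a direction. Thus **lines of $D$ that share $n+1$ edges do not cross.** By (W2), only finitely many lines contain $w$, or any given segment with at least two edges.

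### Step 1. The surgery

The *type* of a line through $w$ is its pair (in-edge, out-edge). A crossing pair through $w$ has types
$$A=(e_1,f_0),\qquad B=(e_0,f_1),\qquad e_0<e_1,\quad f_0<f_1 .$$
Choose the pair so that the rectangle $[e_0,e_1]\times[f_0,f_1]$ is minimal under inclusion. Then every type that occurs in the rectangle is one of its four corners. Indeed, a line of any other type in the rectangle would cross one of the two chosen lines and give a smaller rectangle.

We also write $A$ and $B$ for the corresponding segments of $n+2$ edges. Let there be $p$ lines of type $A$ and $q$ of type $B$. Lines of one type do not cross, so they are ordered from bottom to top. Let $l$ be the top line of type $A$, and $m$ the bottom line of type $B$.

A *strand* is a pair consisting of an $(n+1)$-segment and a line of $D$ containing it. The strands over a directed $(n+1)$-segment are ordered from bottom to top.

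For a directed $n$-segment $\sigma$, let $\mathrm{In}(\sigma)$ be the set of strands over the extensions of $\sigma$ by an in-edge. Order it first by in-edge and then by the order of strands. Define $\mathrm{Out}(\sigma)$ in the same way. The lines through $\sigma$ match $\mathrm{In}(\sigma)$ with $\mathrm{Out}(\sigma)$. An *inversion* consists of two matched pairs whose orders in these two sets disagree. Inversions correspond to crossing lines, so each has distinct in-edges and distinct out-edges.

Change the matching at $w$ by exchanging the outgoing strands of $l$ and $m$. Do the same at every translate of $w$. This is well defined because $w$ has trivial stabilizer. Call the changed pairs *switches*.

Following the new matchings gives bi-infinite chains of strands, which we call *new lines*. Each traces out a line in $\mathcal T$ satisfying (W3). Different chains may trace out the same line, and we count them separately. Modulo $\Gamma$, the chains form a finite list $D'$ of curves. Let $l'$ be the new line that enters $w$ along $m$ and leaves along $l$. Let $m'$ be the one that enters along $l$ and leaves along $m$.

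### Step 2. Inversions after the surgery

We find the new inversions at $w$ that have a common in-edge or out-edge. The pair $l',m'$ has neither. Let $L$ be a third line through $w$.

Suppose that $L$ shares its out-edge with $l'$ or $m'$. Then $L$ did not cross whichever of $l,m$ has that out-edge. So the new pair is an inversion exactly when $L$ lies between $m$ and $l$ in $\mathrm{In}(w)$. The type of such an $L$ lies in the rectangle. Lines of type $(e_0,f_0)$ lie below both $l$ and $m$ in both orders, and lines of type $(e_1,f_1)$ lie above both. We therefore get exactly these *exceptional* inversions:

- *First kind:* $l'$ with one of the $p-1$ remaining lines of type $A$. Here $l'$ leaves $w$ on top.
- *Second kind:* $m'$ with one of the $q-1$ remaining lines of type $B$. Here $m'$ leaves $w$ on the bottom.

If instead $L$ shares its in-edge with $l'$ or $m'$, an inversion requires $L$ to lie between $l$ and $m$ in $\mathrm{Out}(w)$. Again its type lies in the rectangle, and the choice of $l$ and $m$ rules this out.

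So no inversion, at any $n$-segment, has both a common in-edge and a common out-edge. Hence **new lines keep their order as long as they run together.**

This shows that the members of $D'$ are primitive. Indeed, a root of a member acts on the finite ordered set of chains tracing out its line. It preserves the order, so it fixes each chain.

### Step 3. Counting crossings

For a segment $\sigma$, let $Q_\sigma$ count the crossing pairs whose intersection is exactly $\sigma$. Then $k=\sum Q_\sigma$, summed over representatives of the orbits of undirected segments with $Q_\sigma>0$. By the crossing criterion, $Q_\sigma$ is determined by the numbers of lines through the extensions of $\sigma$ by one edge at each end.

The surgery preserves the number of lines through each segment with at most $n+1$ edges. It also preserves the matchings outside the orbit of $w$. So among these terms only $Q_w$ changes.

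Consider a third line through $w$. If its in-edge is outside $[e_0,e_1]$, or its out-edge is outside $[f_0,f_1]$, it contributes as much to $Q_w$ with $l',m'$ as it did with $l,m$. Types $(e_0,f_0)$ and $(e_1,f_1)$ contribute nothing with any of these four lines. Each remaining line of type $A$ or $B$ contributes one less. The pair $l,m$ is also lost. Hence $Q_w$ drops by $p+q-1$.

Now follow the two new lines of an exceptional inversion forward. They have different in-edges at $w$, so they trace out distinct lines and eventually separate. Let $\sigma$ be their last common $n$-segment. They enter it through a common edge, in the order in which they left $w$.

- If they are not inverted at $\sigma$, they cross, with overlap longer than $n$. Call the inversion *good*.
- If they are inverted at $\sigma$, call it *bad*. By Step 2, $\sigma$ is then a translate $hw$ traversed backwards, and the pair is exceptional at $hw$.

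Different good inversions give different orbits of crossing pairs. For suppose that an element carries one overlap to the other. If it preserves direction, it fixes $w$ and is trivial. If it reverses direction, both inversions are bad.

A bad inversion cannot have the same kind at both ends. If both ends were of the first kind, then $l'$ and $hl'$ would both contain the overlap. It would be the segment of $l'$ of a certain length starting with $w$, and also the segment of $hl'$ of that length starting with $hw$. So $h$ would reverse it, contrary to Lemma 7. The same argument applies to $m'$.

Reading overlaps backwards therefore pairs the bad inversions of the two kinds. Let there be $\lambda$ of each kind. Then
$$k(D')\ge k-(p+q-1)+(p+q-2-2\lambda)=k-1-2\lambda .\tag{9}$$
The remaining lines of types $A$ and $B$ cross one another, so also $k(D')\ge(p-1)(q-1)\ge\lambda$.

Finally, take a bad inversion of the first kind. The line $l'$ is on top along the overlap. So it is on the bottom when we look in the direction of $hw$, and therefore $l'=hm'$. We conclude:

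> (†) At the far end of a bad inversion of the first kind, $l'$ passes backwards through a switch at $hw$, and the other line contains $hB$.

### Step 4. The three cases

Give $l$ a coordinate in which the vertices are the integers and $w=[0,n]$. Let $\gamma$ generate the stabilizer of $l$ and translate it by $M>0$.

*Case (M): $l$ and $m$ belong to different members.* Put $a=\gamma$, and let $b$ generate the stabilizer of $m$ in the direction of $w$. The line $l'$ follows $l$ to $aw$, then follows $am$ to $abw$, and repeats. So $D'=(ab)$. All switches are passed forwards, so $\lambda=0$ by (†).

*Case (S): $m=a^{-1}l$, and $aw$ points forwards along $l$.* Normalize $a$ so that $aw=[t,t+n]$ with $0<t<M$. The new curves are $a$ and $b=a^{-1}\gamma$. Again all switches are passed forwards, so $\lambda=0$.

We check that $\gamma=ab$ is a loop decomposition. The crossing gives a loop decomposition whose factors are $\gamma^ja$ and $(\gamma^{j-1}a)^{-1}$, for some $j$. Their translation lengths on $\mathcal T$ are $|t+jM|$ and $|t+(j-1)M|$. By the first formula of (3), applied to the walls, the sum is at most $M$. This forces $j=0$.

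*Case (R): $m=u^{-1}l$, and $uw$ points backwards along $l$.* By Lemma 7 we can normalize $u$ so that
$$uw=[d-n,d],\qquad 2n<d<M .$$
Put $v=u^{-1}\gamma$. The line $l'$ follows $l$ to $uw$, and then follows $ul$ backwards to $u\gamma^{-1}uw$. So the new curve is $\delta=u\gamma^{-1}u=uv^{-1}$.

Give $l'$ the coordinate that agrees with that of $l$ on $[0,d]$. Then $\delta$ translates $l'$ by $M$, and one period of $l'$ consists of
$$w=[0,n],\qquad U=[n,d-n],\qquad uw=[d-n,d],\qquad V=[d,M].$$
Since $f_0\ne f_1$, the translates of $U$ under $\langle u\rangle$ join without backtracking. So $U$ is a fundamental domain for $u$ on its line, which meets $w$ only at the vertex $n$.

Similarly, $u^{-1}V$ is the segment $[d-M,0]$ of $l$. Since $e_0\ne e_1$, it is a fundamental domain for $v$ on its line, which meets $w$ only at the vertex $0$.

The lines of $u$ and $v$ are therefore disjoint. Each of $u,v$ then moves the line of the other off itself, because it moves the projection of that line to its own. By Lemma 4(c), the decomposition $\gamma=uv$ cannot be negative. Hence $T(\gamma)=T(\delta)+T(u)T(v)$.

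*The new curve in (M) or (R) is not a corkscrew.* For $X=Y$, the graph $\mathcal T/\Gamma$ has three edges $\varepsilon_1,\varepsilon_2,\varepsilon_3$ from one vertex to another. Up to symmetry, a corkscrew is the cycle $(\varepsilon_1\bar\varepsilon_2)^N\varepsilon_3\bar\varepsilon_2$. It traverses each edge in only one direction, whereas $\delta$ traverses the image of $w$ in both. It also traverses $\varepsilon_3$ only once. The surgery preserves the total number of traversals of each edge. So if $ab$ in (M) were a corkscrew, one of $a,b$ would miss $\varepsilon_3$ and would be parabolic, which is false.

### Step 5. Paying for the lost crossings in case (R)

It remains to prove $\lambda\le s(u)+s(v)+s(g)$. Consider the $\lambda$ new lines that form bad inversions of the first kind with $l'$.

Suppose that $\lambda_g$ of them belong to $g$. By the pairing in Step 3, $g$ has at least $\lambda_g$ lines of each of the types $A$ and $B$. Hence $s(g)\ge\lambda_g^2\ge\lambda_g$.

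Each of the other $\lambda'=\lambda-\lambda_g$ lines is a translate $L$ of $l'$. By (†), $L\cap l'=[0,d+rM]$ for some $r\ge0$. If $r\ge1$, a generator of the stabilizer of $L$ agrees with $\delta$ on $w$, and so equals $\delta$. This is impossible, since $L$ and $l'$ have different in-edges at $w$. (This is the period argument of [NS, Lemma 1.2].) So $r=0$.

Put $Z=[0,d]$, and let $\hat Z$ be the segment $[-1,d+1]$ of the old line $l$. It begins with $A$ and ends with $uB$. We have shown that $L\supset\hat Z$. Hence there are $\lambda'$ distinct cosets $\langle\delta\rangle h$ with $h\hat Z\subset l'$.

Let $\alpha_U$ and $\beta_U$ be the numbers of translates of $A$ and of $B$ contained in $U$. Define $\alpha_V$ and $\beta_V$ likewise. Translating back to $w$ gives $\alpha_U$ lines of $u$ of type $A$ and $\beta_U$ of type $B$, where lines are indexed by $\Gamma/\langle u\rangle$. The same applies to $V$ and $v$. Thus
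$$s(u)+s(v)\ge\alpha_U\beta_U+\alpha_V\beta_V.\tag{10}$$

We now locate the two ends $hA$ and $huB$ of each $h\hat Z\subset l'$.

*Suppose $hZ$ points backwards.* By Lemma 7 it misses every $\delta^rZ$. So, modulo $\delta$, we have $h\hat Z\subset V$.

*Suppose $hZ=[j,j+d]$ points forwards.* We cannot have $j=0$, since then $h=1$, whereas $\hat Z\not\subset l'$. Nor can we have $0<j\le n$. In that case $w,hw,h^2w,\dots$ would advance along $Z$ without gaps until one of them met $uw$, contrary to Lemma 7. The same argument, with $w$ and $uw$ exchanged, excludes $-n\le j<0$. So, modulo $\delta$, we may take
$$n<j<M-n .$$
By Lemma 7, $hw$ misses $uw$, and $huw$ misses $\delta w$. It follows that
$$hA\subset U\ \text{ or }\ hA\subset V,\qquad\text{and}\qquad huB\subset V\ \text{ or }\ huB\subset\delta U .$$

For both orientations, then, each end lies in $U$ or in $V$ modulo $\delta$. Therefore
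$$\alpha_U+\alpha_V\ge\lambda',\qquad\beta_U+\beta_V\ge\lambda'.$$
If the two ends always lie in the same one of $U,V$ modulo $\delta$, the right side of (10) is at least $\lambda'$.

Suppose instead that $hA\subset U$ and $huB\subset V$ for some $h$. Then $j+d<M$. Let $r\geq1$ be the largest integer with $hA,\dots,h^rA\subset U$. The segment $h^{r+1}A$ is the shift of $h^rA$ by $j$, and it extends beyond the right end of $U$. Its middle part $h^{r+1}w$ misses $uw$, so lies to the right of $uw$. The right endpoint of $h^{r+1}A$ is at most $d-n+j<M$. Hence $h^{r+1}A\subset V$. Thus $\alpha_U,\alpha_V\ge1$, and the right side of (10) is at least $\beta_U+\beta_V\ge\lambda'$.

The last possibility, $hA\subset V$ and $huB\subset\delta U$, is the mirror image. Applying powers of $\delta^{-1}h$ to $uB$ gives a translate of $B$ in $\delta^{-1}V$. So $\beta_U,\beta_V\ge1$, and the right side of (10) is at least $\alpha_U+\alpha_V\ge\lambda'$.

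In every case $s(u)+s(v)\ge\lambda'$. ∎

## 6. Proof of Theorems 1 and 2

Write $T(g_p)=2+\eta_p$, with $\eta_p\geq 0$. For $r\ge2$,
$$\prod_pT(g_p)-2^r\ \ge\ 2^{r-1}\sum_p\eta_p+2^{r-2}\sum_{p<q}\eta_p\eta_q\ \ge\ \sum_{p<q}\big(T(g_p)T(g_q)-4\big).\tag{11}$$
So Theorem 2 for a list follows from Theorem 2 for the pairs in it.

We prove Theorem 1, and Theorem 2 for pairs, together with their equality statements, by induction on total length. This is legitimate because only finitely many total lengths lie below any bound. At each length we treat single elements first.

### One curve

Let $k=s(\gamma)$. The case $k=0$ is trivial. If $k\ge1$ and $\gamma=h^r$ with $r\ge2$, then
$$T(\gamma)-2=4\sinh^2\frac{r\ell(h)}4>r^2\big(T(h)-2\big)\ge4r^2s(h)=4k .$$
So let $\gamma$ be primitive, and apply Proposition 8.

**(S), positive.** By induction,
$$T(\gamma)=T(a)T(b)+T(a^{-1}b)\ge4(k-1)+4+2=4k+2 .$$
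Equality requires that $a^{-1}b$ be parabolic and that $(a,b)$ give equality in Theorem 2. If $i(a,b)=1$, then $a^{-1}b$ has odd intersection number with $a$, so it is not parabolic. Hence $a$ and $b$ are parabolic, and (K) applies.

**(S), negative.** Assume $T(a)\le T(b)$. By (7) and induction,
$$T(\gamma)\ge4s(b)+2+4\big(s(a)+i(a,b)+1\big)\ge4k+2 .$$
By Lemma 5, equality forces a corkscrew.

**(R).** The elements $\delta,u,v$ have smaller trace than $\gamma$. Hence
$$T(u)T(v)\ge(4s(u)+2)(4s(v)+2)\ge8\lambda+4,$$
$$T(\gamma)\ge4(k-1-2\lambda)+2+8\lambda+4=4k+2 .$$
Equality requires $T(\delta)=4s(\delta)+2$. Since $\delta$ is not a corkscrew, it must be parabolic. Then $\lambda=0$, $k=1$ and $T(\gamma)=6$. So $u$, $v$ and $u^{-1}v$ are parabolic, and (K) applies.

Conversely, a $k$-corkscrew has trace $4k+2$ and at least $k$ self-intersections. It therefore has exactly $k$, and gives equality.

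### Two curves

Let $D$ be a pair of primitive elements, and put $k=k(D)$. The case $k=0$ is trivial, so assume $k\ge1$.

If one element is parabolic, the product of the traces is at least $2(4k+2)>4k+4$. If both represent the same geodesic, with $s$ self-intersections, then $k=4s$ and the product is at least $(4s+2)^2>4k+4$.

Otherwise Proposition 8 applies. In cases (S) and (R), write $D=(g,\gamma)$ and $G=T(g)$.

**(S), positive.** By induction and (11),
$$G\,T(\gamma)>G\,T(a)T(b)\ge8+4k(D')\ge4k+4 .$$

**(S), negative.** Let $x=T(a)\le y=T(b)$. By (6), $(G-1)(T(\gamma)-y)\ge Gx$. By (7) and induction,
$$\begin{aligned}G\,T(\gamma)&\ge Gy+\big(T(\gamma)-y\big)+Gx\\&\ge\big(4k(g,b)+4\big)+4\big(s(a)+i(a,b)+1\big)+\big(4i(g,a)+4\big)\\&=4k(D')+12>4k+4 .\end{aligned}$$

**(R).** We have
$$G\,T(u)T(v)\ge(4s(g)+2)(4s(u)+2)(4s(v)+2)\ge16\lambda+8 .$$
Applying the induction hypothesis to $(g,\delta)$ gives
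$$G\,T(\gamma)\ge4(k-1-2\lambda)+4+16\lambda+8>4k+4 .$$

**(M).** Put $x=T(a)$, $y=T(b)$ and $J=i(a,b)\ge1$. There are three subcases.

*Both curves are simple.* By the Cauchy–Schwarz inequality and Lemma 3(a),
$$xy\ge4+\sqrt{(x^2-4)(y^2-4)}\ge4+4J .$$
The last inequality is strict unless $J=1$.

*Exactly one curve, say $a$, is simple.* Then $y\ge4s(b)+2\ge6$, and it suffices to show that $(x-1)y>4J+2$. This is clear for $J=1$. For $J\ge2$, put $e=x-2>0$ and $t=y-2\ge4$. By Lemma 3(b),
$$\begin{aligned}\big((x-1)y-2\big)^2-16J^2&\ge\big(t+e(t+2)\big)^2-4e(e+4)t\\&>t^2(1+e^2)+2et(t-6)\\&\ge2et(2t-6)>0 .\end{aligned}$$

*Neither curve is simple.* We may assume $6\le x\le y$. Put $c=a^{-1}b$. The curve $ab$ is not a corkscrew, and $s(ab)\ge k-1\ge2$. So induction gives $T(ab)>4k-2$. If $T(c)\ge6$, then (1) gives $xy>4k+4$.

Suppose that $T(c)<6$. Then $s(c)=0$ by induction. Since $\operatorname{tr}[a,c]=\operatorname{tr}[a,b]<2$, the element $c$ is hyperbolic and its axis crosses that of $a$. Put $I=i(a,c)$. Applying (2) to $b=ac$ gives $J\le2s(a)+I$. Hence
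$$4k\le3(x-2)+(y-2)+4I .$$
Since $y\ge x$, we have $xy-4-3(x-2)-(y-2)\ge(x-2)^2$. So it suffices to prove
$$4I<(x-2)^2.\tag{12}$$
By Lemma 3(a), every $h\neq1$ satisfies
$$4\,i(c,h)\le\sqrt{32}\,\sqrt{T(h)^2-4}.\tag{13}$$
For $x\ge10$ this gives $4I<6x\le(x-2)^2$.

For $x<10$, take a loop decomposition $a=a_1a_2$ with $T(a_1)\le T(a_2)$. If it were negative, Lemma 4(c) and induction would give $T(a_2)\ge6$, and then (6) would give $x\ge10$. So it is positive:
$$x=T(a_1)T(a_2)+T(a_1^{-1}a_2).$$
Thus $T(a_1^{-1}a_2)\le x-4$. Writing $T(a_j)=2\cosh\theta_j$ with $\theta_j\geq0$, we also have
$$2\cosh(\theta_1+\theta_2)\le T(a_1)T(a_2)-2\le x-4 .$$
Combine these bounds with (4), (13) and $\sinh\theta_1+\sinh\theta_2\le\sinh(\theta_1+\theta_2)$. We obtain
$$16I^2\le32\big((x-4)^2-4\big)=32(x-2)(x-6)<(x-2)^4 .$$
The last step uses $16(x-6)\le(x-2)^2$ and $x-2>2$. This proves (12) and completes the induction. ∎

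## References

[AN] M. Arenas and M. Neumann-Coto, *Taut smoothings of arcs and curves*, arXiv:2402.06623.

[B] A. Basmajian, *Universal length bounds for non-simple closed geodesics on hyperbolic surfaces*, J. Topol. 6 (2013), 513–524.

[BPV] A. Basmajian, H. Parlier and H. Vo, *The shortest non-simple closed geodesics on hyperbolic surfaces*, arXiv:2210.12966.

[Bo] F. Bonahon, *The geometry of Teichmüller space via geodesic currents*, Invent. Math. 92 (1988), 139–162.

[Bu] P. Buser, *Geometry and Spectra of Compact Riemann Surfaces*, Birkhäuser, 1992, Chapter 4.

[CM] M. Culler and J. Morgan, *Group actions on $\mathbb R$-trees*, Proc. London Math. Soc. 55 (1987), 571–604.

[G] W. Goldman, *Trace coordinates on Fricke spaces of some simple hyperbolic surfaces*, in Handbook of Teichmüller Theory II, EMS, 2009.

[NS] M. Neumann-Coto and P. Scott, *A geometric property of closed geodesics on hyperbolic surfaces*, arXiv:1905.10722.

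[PH] R. Penner and J. Harer, *Combinatorics of Train Tracks*, Princeton University Press, 1992.

[S1] W. Shen, *Nonsimple closed geodesics with given intersection number on hyperbolic surfaces*, arXiv:2305.00638.

[S2] W. Shen, *Closed geodesics on hyperbolic surfaces with few intersections*, arXiv:2403.00243.

[SW] W. Shen and J. Wang, *Minimal length of nonsimple closed geodesics on hyperbolic surfaces*, arXiv:2207.08360.

[T] D. Thurston, *Positive basis for surface skein algebras*, Proc. Natl. Acad. Sci. USA 111 (2014), 9725–9732.

[Y] A. Yamada, *On Marden's universal constant of Fuchsian groups II*, J. Analyse Math. 41 (1982), 234–248.
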